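\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ff{\mathrm I\!\mathrm I}
\def\imt{\mathrm{inter}}
\def\grad{\mathrm{grad}\,}
\def\dv{\mathrm{div}}
\def\L{\Lambda}
\def\S{\mathrm{Sym}}
\def\tr{\mathrm{tr}}
\def\vol{\mathrm{vol}}
\def\ins{\,\lrcorner\,}
\def\<#1,#2>{\langle #1,#2\rangle}
\def\proof{\noindent\textbf{Proof:}\quad}
\def\pfill{\par\vskip3mm\noindent}
\def\qed{\ensuremath{\hfill\Box}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\begin{document}
\title{About the Index Densities of Riemannian Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}
 \textbf{Abstract}\\[11pt]
 \parbox{412pt}{\quad
  Every top degree form with the correct integral on a closed, connected,
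  oriented manifold of dimension $4m$ is shown to be the $\widehat A$--form
  of a smooth Riemannian metric. The same holds for the $L$--form and for
  every polynomial in the Pontryagin forms in which $p_1^m$ occurs. The
  solutions are $C^{1,\alpha}$--dense among all metrics for $\alpha<\frac12$,
  and this threshold is sharp in dimension $4$. For generic data near a
  connected boundary the Atiyah--Patodi--Singer formula is the only
  constraint on the index density.}
\end{center}

\section{Introduction}
 The local index theorem attaches to a Riemannian metric in dimension $4m$
 two differential forms of top degree, the $\widehat A$--form and the
 $L$--form. Their integrals are well understood. On a closed manifold they are
 characteristic numbers, and on a manifold with boundary they are determined
 by an index, an $\eta$--invariant and a transgression term \cite{aps}.
 Weingart \cite{w} turned this relation into a tool: he calculated the
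 integrals of all multiplicative sequences over balls bounding Berger spheres
 and read off the $\eta$--invariants. Much less is known about the integrands.
 Does the vanishing of the signature allow for a metric whose $L$--form
 vanishes identically? More generally, does the index formula capture
 everything that an index density has to satisfy?

 In this article we answer both questions affirmatively. The corresponding
 problem for the curvature form of a surface was solved by Wallach and Warner
 \cite{ww}, see \cite{kw} and \cite{gl} for the curvature function, and for
 the first Chern form of a K\"ahler metric it is the Calabi conjecture proved
 by Yau \cite{y}. Higher characteristic forms have been prescribed for
 connections on auxiliary bundles, notably by Datta \cite{d} and Pingali
 \cite{pi}. For the Pontryagin forms of the Levi--Civita connection we know of
 no general existence result, not even for the equation $p_1(g)=0$ on
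 $4$--manifolds of signature zero. These forms are conformally invariant
 \cite{cs}, so the usual reduction to an equation for a conformal factor is
 not available.

 \pfill
 Consider a real polynomial $P$ in $p_1,\ldots,p_m$, homogeneous of degree
 $n=4m$, and write $P(g)$ for the associated $n$--form of a metric $g$ on an
 $n$--manifold. Let $c_P$ be the coefficient of $p_1^m$ in $P$. If $P$ is the
 top term of the multiplicative sequence of an even power series $F(z)$, then
 $c_P$ is the coefficient of $z^{2m}$ in $F$. On a manifold with boundary we
 will ask the boundary to be regular in the sense of Definition \ref{reg}.
 This is an open and dense condition on the metric, and it is void for closed
 manifolds.

 \begin{Theorem}[Prescribed Pontryagin Forms]
 \hfill\label{main}\break
  Let $M$ be a compact, connected, oriented manifold of dimension $n=4m$ with
  empty or connected boundary and suppose $c_P\neq0$. Let $g_0$ be a metric
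  with regular boundary and $\omega$ a smooth $n$--form equal to $P(g_0)$ near
  $\partial M$. There is a smooth metric $g$, equal to $g_0$ near
  $\partial M$, with
  $$
   P(\,g\,)\;\;=\;\;\omega
  $$
  if and only if $\int_M\omega=\int_MP(g_0)$. In this case $g$ can be chosen
  arbitrarily close to $g_0$ in the $C^{1,\alpha}$--topology for every given
  $\alpha<\frac12$.
 \end{Theorem}

 \noindent
 The proof slices $M$ by the level sets of a Morse function and transports the
 density $P(g)$ along the slices with circularly polarized waves in the
 metric. Section \ref{hyp} describes the hypersurfaces along which this is
 possible. Section \ref{gen} shows that all slices of a generic metric are of
 this kind. It rests on a codimension estimate for powers of the $4$--form
 $g(d^\nabla\ff,d^\nabla\ff)$, the form which governs Weingart's transgression
 formula for permeable hypersurfaces. Section \ref{wave} turns the waves into
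 exact smooth solutions, and the final Section \ref{fin} deals with the
 critical points and with the transport across the slices. The analysis
 borrows three ideas from the theory of isometric immersions, for which
 \cite{gr} is a general reference: the use of the quadratic effect of an
 oscillation \cite{n1}, the absorption of errors into its amplitude \cite{ka}
 and smoothing between the steps \cite{n2}.

 \pfill
 The coefficients of $z^{2m}$ in $\frac{z/2}{\sinh z/2}$ and
 $\frac z{\tanh z}$ are non--zero multiples of the Bernoulli number $B_{2m}$,
 so Theorem \ref{main} applies to both classical index densities in all
 dimensions:

 \begin{Corollary}[Converse of the Local Index Theorem]
 \hfill\break
  On a closed, connected, oriented manifold $M$ of dimension $4m$ a top degree
  form $\omega$ is the $L$--form of a metric if and only if
  $\int_M\omega=\mathrm{sign}\,M$. It is the $\widehat A$--form of a metric if
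  and only if $\int_M\omega=\widehat A(M)$.
 \end{Corollary}

 \noindent
 On a spin manifold with boundary the condition of Theorem \ref{main} for the
 $\widehat A$--form reads
 $$
  \int_M\omega\;\;=\;\;\mathrm{ind}\,D\;+\;
  {\textstyle\frac12}\,(\,\eta+\dim\ker D_{\partial M}\,)\;+\;
  \int_{\partial M}T(\,g^{\mathrm{collar}},\,g_0\,)
 $$
 by \cite{aps}. Here $g^{\mathrm{collar}}$ is a product near the boundary
 inducing the same boundary metric as $g_0$, $D$ is its Dirac operator with
 spectral boundary conditions and $T$ is the transgression form (\ref{trans}).

 In dimension $4$ we have $4\pi^2p_1(g)=(|W^+|^2-|W^-|^2)\,\vol_g$. Given a
 function $f$ and a volume form with $\int f\,\vol=12\pi^2\,\mathrm{sign}\,M$
 we can solve $4\pi^2p_1(g)=f\,\vol$ and then achieve $\vol_g=\vol$ by a
 conformal change. This gives an analogue of the theorem of Kazdan and Warner:

 \begin{Corollary}[Weyl Curvature in Dimension Four]
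 \hfill\break
  A smooth function $f$ on a closed, connected, oriented $4$--manifold $M$
  equals $|W^+|^2-|W^-|^2$ for some metric if and only if either
  $f\cdot\mathrm{sign}\,M$ is positive somewhere, or $\mathrm{sign}\,M=0$ and
  $f$ changes sign or vanishes identically. In particular $M$ is an oriented
  boundary if and only if it has a metric with $|W^+|=|W^-|$ at every point.
 \end{Corollary}

 \noindent
 The threshold $\frac12$ is sharp in dimension $4$. There the transgression
 form is a multiple of $\tr(2\Gamma R+\Gamma d^\nabla\Gamma+\frac23\Gamma^3)$,
 where $\Gamma$ is the difference of the two connections. It tends to zero as
 a distribution if $\Gamma\to0$ in $C^0\cap H^{\frac12}$. For $\alpha>\frac12$
 the approximation statement therefore fails for every $\omega\neq P(g_0)$.

 Some restriction on the degree is necessary as well. For large $r$ the
 $r$--jets of closed $4$--forms outnumber the $(r+2)$--jets of metrics as soon
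 as $\binom{n-1}3>\binom{n+1}2$, so for $n\geq9$ a generic closed $4$--form is
 not even locally of the form $p_1(g)$. We leave open the polynomials with
 $c_P=0$, such as $p_m$ for $m\geq2$, and boundaries which are not regular,
 such as totally geodesic ones.

\section{Geometry of Regular Hypersurfaces}\label{hyp}
 In this section we introduce two tensors on a hypersurface, which describe
 the first and the second order response of $P(g)$ to an oscillation of the
 metric in the normal direction. Throughout we put $k:=2m$ and $d:=n-1$.

 \pfill
 Writing $P$ in terms of traces of even powers we regard it as an invariant
 polynomial of degree $k$ on $\mathfrak{gl}(n)$ and use the same letter for
 its polarization. The difference $\Gamma$ of the Levi--Civita connections of
 $g+u$ and $g$ is given by
 \begin{equation}\label{chr}
  2\,(g+u)(\Gamma_XY,Z)\;\;=\;\;
  (\nabla_Xu)(Y,Z)\;+\;(\nabla_Yu)(X,Z)\;-\;(\nabla_Zu)(X,Y)
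 \end{equation}
 With $R_s:=R+s\,d^\nabla\Gamma+s^2\,\Gamma\wedge\Gamma$ the transgression
 formula \cite{cs} reads:
 \begin{equation}\label{trans}
  P(g+u)-P(g)\;=\;d\,T(g,g+u)
  \qquad
  T(g,g+u)\;:=\;k\int_0^1P(\Gamma,R_s,\ldots,R_s)\,ds
 \end{equation}
 We write $\Gamma'(u)$ and $T'(u)=kP(\Gamma'(u),R,\ldots,R)$ for the parts
 linear in $u$. As in \cite{w} we put $(X\wedge Y)Z:=g(X,Z)Y-g(Y,Z)X$, and for
 a symmetric tensor $A$ we denote by $A\wedge Y$ the endomorphism valued
 $1$--form $X\mapsto AX\wedge Y$. At a point with $\nabla u=dt\otimes A$ we
 find:
 \begin{equation}\label{symb}
  \Gamma'(u)\;\;=\;\;{\textstyle\frac12}\,(\;dt\otimes A\;-\;A\wedge\grad t\;)
 \end{equation}

 Let $\Sigma$ be a hypersurface with unit normal $N$, induced metric $h$ and
 second fundamental form $\ff$. The Levi--Civita connection restricts to
 $\nabla^h+\ff\wedge N$ along $\Sigma$, and by the equations of Gau\ss\ and
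 Codazzi its curvature restricts to
 $$
  R|_\Sigma\;\;=\;\;R^\imt\;+\;v\wedge N\qquad\qquad v\;:=\;d^\nabla\ff
 $$
 The intermediate curvature $R^\imt$ differs from the curvature of $h$ by a
 term quadratic in $\ff$. For $A,A'\in\S^2T^*\Sigma$ we define forms of degree
 $d$ and $d-1$ on $\Sigma$ by:
 $$
  E(A):=k\,P(A\wedge N,R,\ldots,R)
  \qquad
  B(A,A'):=k(k-1)\,P(A\wedge N,A'\wedge N,R,\ldots,R)
 $$
 They depend only on the Cauchy data $(h,\ff)$, and $B$ is skew in $A,A'$. A
 skew form of the same origin appears in \cite{fm} as a presymplectic
 structure on a space of metrics. Using a volume form on $\Sigma$ we often
 regard $E(A)$ as a number and $B(A,A')$ as a tangent vector. Symmetric
 tensors on $M$ are inserted into $E$ and $B$ by restriction.

 \begin{Definition}[Regular Hypersurface]
 \hfill\label{reg}\break
  Where $E\neq0$, the vector fields $B(A,A')$ with $A,A'$ sections of $\ker E$
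  are called flux fields. The hypersurface is regular at $x$ if $E_x\neq0$, if
  the flux fields and their iterated brackets span $T_x\Sigma$, and if the
  function $E(\ff)$ on $\Sigma$ does not vanish to infinite order at $x$.
 \end{Definition}

 \noindent
 Regularity is witnessed by a finite jet of $(h,\ff)$ and is thus an open
 condition. Once a function $t$ with $dt\neq0$ is fixed, we call a metric
 regular at $x$ if the level set through $x$ is, and $E$ and $B$ refer to the
 level sets with $N=\grad t/|dt|$.

 \begin{Lemma}[Variations in the Normal Direction]
 \hfill\label{var}\break
  If $u=0$, $\nabla u=0$ and $\nabla^2u=dt\otimes dt\otimes A$ at a point,
  then at this point:
  \begin{equation}\label{aff}
   P(g+u)\;\;=\;\;P(g)\;-\;{\textstyle\frac12}\,|dt|\;dt\wedge E(A)
  \end{equation}
  Moreover for every function $\varphi$ and every level set $\Sigma$:
  \begin{equation}\label{lapse}
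   T'(\,\varphi\,dt^2\,)|_\Sigma\;\;=\;\;
   -\,{\textstyle\frac12}\,|dt|^2\,\varphi\,E(\ff)
  \end{equation}
 \end{Lemma}

 \proof
 In the first case the curvature changes by
 $-\frac12dt\wedge(A\wedge\grad t)$ according to (\ref{symb}), and this term
 enters $P$ at most once because $dt\wedge dt=0$. In the second case the
 symmetric part of $\Gamma'$ does not contribute to $T'$, since odd powers of
 $R$ are skew. For $X$ tangent to $\Sigma$ equation (\ref{chr}) gives
 $\frac12\varphi\,\nabla_X\grad t\wedge\grad t
 =-\frac12|dt|^2\varphi\,\ff X\wedge N$ for the skew part of $\Gamma'_X$.
 \qed

\section{Genericity of Regular Hypersurfaces}\label{gen}
 In order to make all level sets regular at all points of an $n$--manifold we
 have to show that regularity fails only in codimension greater than $n$. This
 section is the only place where the hypothesis $c_P\neq0$ is used.

 \pfill
 Let $V$ be the complexification of $T_x\Sigma$, identified with its dual,
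 with orthonormal basis $e_1,\ldots,e_d$. The tensor $v=\sum v_i\otimes e_i$
 lies in
 $$
  H\;\;:=\;\;\{\;v\in\L^2V\otimes V\;|\;{\textstyle\sum}\,e_i\wedge v_i=0\;\}
 $$
 and for $a\in V$ we write $v_a:=\sum\<a,e_i>v_i$. The space $H$ is spanned by
 the tensors $\xi\wedge A:=\sum(\xi\wedge Ae_i)\otimes e_i$ with $A$
 symmetric, so every real $v\in H$ is attained by a suitable choice of the
 first derivatives of $\ff$. We put:
 $$
  \Omega:=\sum v_i\wedge v_i\qquad
  \<A,v>:=\sum Ae_i\wedge v_i\qquad
  \<A,A'>:=\sum Ae_i\wedge A'e_i
 $$
 For fixed $R^\imt$ the tensors $E$ and $B$ are polynomials in $v$, whose
 parts of top degree $k-1$ and $k-2$ are obtained by setting $R^\imt=0$. The
 matrix $v\wedge N$ has rank two, so its first Pontryagin form is
 $\Omega/4\pi^2$ and the others vanish. Thus
 $P(v\wedge N)=c_P(\Omega/4\pi^2)^m$, and up to a common non--zero factor the
 top parts are:
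 $$
  E^0(A)=\<A,v>\,\Omega^{m-1}
  \qquad
  B^0(A,A')=\<A,A'>\,\Omega^{m-1}+2(m-1)\,\<A,v>\<A',v>\,\Omega^{m-2}
 $$
 The derivative of $E^0(A)$ in the direction $\xi\wedge A'$ is
 $-\xi\wedge B^0(A,A')$. We will also use the cyclic sum
 $$
  Y(A_1,A_2,A_3)\;:=\;E(A_1)B(A_2,A_3)+E(A_2)B(A_3,A_1)+E(A_3)B(A_1,A_2)
 $$
 and its top part $Y^0$. Where $E\neq0$, the values of $Y$ generate the same
 module of vector fields as the flux fields.

 We pass to top parts by means of the following principle. If complex
 polynomials $f_i$ have degree at most $d_i$ and homogeneous parts $f^0_i$ of
 degree $d_i$, then
 \begin{equation}\label{lead}
  \dim\,\{\,f_i=0\textrm{ for all }i\,\}\;\;\leq\;\;
  \dim\,\{\,f^0_i=0\textrm{ for all }i\,\}
 \end{equation}
 because the asymptotic cone of the first set is contained in the second.

 \begin{Lemma}[A Tensor of Full Rank]
 \hfill\label{full}\break
  For some $v\in H$ the values of $Y^0$ span $V$. The polynomial
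  $v\mapsto E^0(A)$ vanishes identically only if $A$ is a multiple of the
  identity.
 \end{Lemma}

 \proof
 In dimension $4$ a generic $v$ has $\Omega\neq0$, and the $3$--forms
 $a\wedge v_{a'}-a'\wedge v_a$ span $\L^3\C^4$. In fact the first property
 holds for $(v_1,\ldots,v_4)=(e_{12}+e_{34},0,e_{14},0)$ and the second for
 $v_i=e_i\wedge e_{i+1}$ with cyclic indices. Split
 $V=\C^3\oplus V_1\oplus\ldots\oplus V_{m-1}$ orthogonally with $\dim V_i=4$.
 Let $v$ be the sum of such generic tensors on the $V_i$ and of
 $(e_{23},-e_{31},0)$ on $\C^3$. Then $E^0(A)$ is a non--zero multiple of
 $A_{11}-A_{22}$.

 For off--diagonal $A,A'\in\S^2\C^3$ we have
 $B^0(A,A')=\<A,A'>\Omega^{m-1}$, and these vectors span $\C^3$. For
 $A=e_1\otimes a+a\otimes e_1$ with $a\in V_i$ we have $E^0(A)=0$ and
 $\<A,v>=a\wedge e_{23}+e_1\wedge v_a$. Two such tensors satisfy
 $$
  \<A,v>\<A',v>\;\;=\;\;-\,e_{123}\wedge(\,a\wedge v_{a'}-a'\wedge v_a\,)
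 $$
 so the corresponding vectors $B^0(A,A')$ span $V_i$ modulo $\C^3$. This
 proves the first claim. The tensors $A$ with $E^0(A)\equiv0$ form a proper
 $\mathbf{SO}(V)$--submodule of $\S^2V$ containing the identity, which proves
 the second.
 \qed

 \pfill
 The estimate for the codimension of $\{Y^0=0\}$ restricts $B^0$ to affine
 subspaces on which $\Omega$ grows like $\sigma\wedge x$, with a fixed
 symplectic $2$--form $\sigma$ and a free $2$--form $x$. The next lemma
 treats such products, and the one after it provides the form $\sigma$.

 \begin{Lemma}[Powers of a Product of Two--Forms]
 \hfill\label{pencil}\break
  Let $m\geq2$, let $F$ be a complex vector space of dimension $4m-2$ with a
  hyperplane $F_0$, and let $\sigma\in\L^2F$ be non--degenerate. The set of
  $x\in\L^2F$ with $\L^2F_0\wedge(\sigma\wedge x)^{m-1}=0$ has codimension
  greater than $4m$.
 \end{Lemma}

 \proof
 For $m=2$ multiplication with $\sigma$ is an isomorphism $\L^2F\to\L^4F$ and
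 the codimension is $\dim\L^2F_0=10$. Let $m\geq3$ and $l:=2m-1$. The map
 $x\mapsto S:=\sigma^{-1}x$ identifies $\L^2F$ with the space $\mathfrak p$ of
 $\sigma$--selfadjoint endomorphisms of $F^*$. By the classification of
 complex skew pencils \cite{th}, every $S\in\mathfrak p$ is similar to a sum
 $S_0\oplus S_0$, and similar elements of $\mathfrak p$ are conjugate under
 the symplectic group. The map $\mathrm{ad}\,S$ interchanges the summands of
 $\mathfrak{gl}=\mathfrak{sp}\oplus\mathfrak p$ and its two restrictions are
 adjoint up to sign. Hence the symplectic orbit of $S$ has half the dimension
 of its similarity class. Its codimension in $\mathfrak p$ is thus $2z-l$,
 where
 $$
  z\;\;=\;\;\sum(2i-1)\,d_i\;\;\geq\;\;3l\,-\,2d_1
 $$
 is the dimension of the centralizer of $S_0$ and $d_1\geq d_2\geq\ldots$ are
 the degrees of its invariant factors. The orbits with $d_1\leq j$ come in
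 finitely many families with at most $j$ parameters. Therefore the elements
 with minimal polynomial of degree at most $j$ have codimension at least
 $5(l-j)$.

 The skew form $\psi:F\to F^*$ dual to $(\sigma\wedge x)^{m-1}$ is, up to a
 constant, the coefficient of $s^{m-1}$ in
 $\mathrm{Pf}(\sigma+sx)\,(1+sS)^{-1}\sigma^{-1}$. So $\psi=Q(S)\,\sigma^{-1}$
 for a polynomial $Q$ of degree exactly $m-1$. Our condition on $x$ says
 $\psi=\pi\wedge\pi'$, where $\pi\in F^*$ is a fixed covector with kernel
 $F_0$. If $\psi=0$, then $d_1\leq m-1$. Otherwise $S\psi$ is skew with image
 in the plane $\mathrm{im}\,\psi$ and hence a multiple of $\psi$, so that
 $d_1\leq m$ and $\pi$ is an eigenvector of $S$.

 The elements with $d_1\leq m-1$ have codimension at least $5m$. If $d_1=m$,
 then all eigenspaces of $S$ have codimension at least $2(m-1)$. Since the
 symplectic group is transitive on non--zero vectors, the elements with
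 $d_1=m$ and eigenvector $\pi$ have codimension at least
 $5(m-1)+2(m-1)>4m$.
 \qed

 \begin{Lemma}[Contraction with Isotropic Vectors]
 \hfill\label{iso}\break
  Let $m\geq2$ and let $Z\subset H$ be an irreducible subvariety of
  codimension at most $4m$. There are $v\in Z$ and an isotropic vector
  $p\neq0$ such that $v_p$ is non--degenerate on $p^\perp$.
 \end{Lemma}

 \proof
 Suppose not. Choose a smooth point $v\in Z$ such that, for generic isotropic
 $p$, the rank of $v_p$ on $p^\perp$ is the largest one occurring for any
 element of $Z$ and any $p$. If $a,b\in p^\perp$ are independent vectors in
 the kernel, then the functional $\dot v\mapsto\dot v_p(a,b)$ vanishes on
 $T_vZ$, since the rank cannot increase along $Z$. The dual
 $H^*=(\L^2V\otimes V)/\L^3V$ embeds into the quadratic maps $V\to V$ by
 sending $L\otimes p$ to
 $$
  p\cdot L:\;\;y\;\longmapsto\;\<p,y>\;y\ins L
 $$
 Thus the conormal space $\mathcal N$ of $Z$ at $v$ meets
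 $p\cdot\L^2(p^\perp)$ non--trivially for generic isotropic $p$, and by
 continuity for all of them. We show that this forces
 $\dim\mathcal N\geq d+2=4m+1$.

 Split $V=\C p\oplus V_0\oplus\C q$ with isotropic $p,q$ and $\<p,q>=1$, and
 give the summands the weights $-1,0,1$. The corresponding one--dimensional
 torus and the orthogonal maps
 $$
  \exp n_w:\qquad
  p\mapsto p+w-{\textstyle\frac12}\<w,w>q\qquad
  y\mapsto y-\<w,y>q\qquad q\mapsto q\qquad\quad(\,w,y\in V_0\,)
 $$
 generate a connected solvable group. The subspaces of $H^*$ with the above
 property form a closed invariant subset of a Grassmannian. By Borel's fixed
 point theorem \cite{bo} we may assume that $\mathcal N$ is invariant under
 this group. Then $\mathcal N$ is graded and contains some $p\cdot L\neq0$
 with either $L\in\L^2V_0$ or $L=p\wedge y_0$, $y_0\in V_0$. It also contains
 all $n_w^j(p\cdot L)$, and different $j$ give different weights.

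 The map $n_w(p\cdot L)$ restricts on $V_0$ to $y\mapsto\<w,y>\,y\ins L$, so
 $j=1$ contributes $d-2$ dimensions. If $L\in\L^2V_0$, the part of
 $\exp n_w(p\cdot L)$ cubic in $w$ is
 $\frac12\<w,w>\,q\cdot(q\wedge w\ins L)$. Thus $j=3$ contributes at least two
 dimensions and $j=2$ at least one. If $L=p\wedge y_0$, the quartic part is
 $\frac14\<w,w>^2q\cdot(q\wedge y_0)$ for $w\perp y_0$, so each of $j=2,3,4$
 contributes. In both cases $\dim\mathcal N\geq1+(d-2)+3$.
 \qed

 \begin{Lemma}[Codimension of the Degenerate Tensors]
 \hfill\label{codim}\break
  For every value of $R^\imt$ the set of $v\in H$ with $Y=0$ has codimension
  greater than $n$. In particular this is true for the set with $E=0$, and for
  the real points of both sets.
 \end{Lemma}

 \proof
 By (\ref{lead}) it suffices to consider $Y^0$. If $Y^0=0$ and $E^0\neq0$,
 then all the skew forms $\xi\wedge B^0$ on $\S^2V$ are divisible by $E^0$ and
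 have rank at most $2$. For $m=1$ these forms have rank $4$ for generic $\xi$,
 while $E^0$ is linear in $v$ of rank $5$. This settles the case $m=1$.

 Let $m\geq2$ and suppose that a component $Z$ of $\{Y^0=0\}$ has codimension
 at most $4m$. Choose $v\in Z$ and $p$ by Lemma \ref{iso}, split $V$ as in its
 proof and put $F:=V_0\oplus\C q\cong V/\C p$. The class $\sigma\in\L^2F$ of
 $v_p$ is non--degenerate. For $x\in\L^2F$ the tensor
 $$
  v(x)\;\;:=\;\;v\;+\;x\otimes p\;+\;
  {\textstyle\frac12\sum}\,(\,p\wedge e_i\ins x\,)\otimes e_i
 $$
 lies in $H$. Modulo forms divisible by $p$ its $4$--form is
 $\Omega+2\sigma\wedge x$, and $\<A,v(x)>\equiv\<A,v>$ for $A\in\S^2V_0$. On
 $\S^2V_0$ the skew form $p\wedge B^0$ at $v(x)$ is therefore a polynomial in
 $x$ of degree at most $m-1$, with top part
 $$
  p\wedge\<A,A'>\wedge(2\,\sigma\wedge x)^{m-1}\;\;=\;\;
  \tr(\,\tau(x)\,[A,A']\,)
 $$
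 Here $\tau(x)\in\mathfrak{so}(V_0)$ vanishes exactly on the set of Lemma
 \ref{pencil} with $F_0=V_0$.

 The rank of this top part is the rank of $\tau(x)$ acting on $\S^2V_0$. As
 $\mathfrak{so}(V_0)$ is simple, the minimum over all $\tau\neq0$ is attained
 at a highest weight vector. This has Jordan blocks $2,2,1,\ldots,1$ on $V_0$.
 On $\S^2V_0$ it has three blocks of size $3$ and $2(\dim V_0-4)$ blocks of
 size $2$, so the minimal rank is $2\dim V_0-2=8m-8$.

 We claim that the generic rank $r$ of $p\wedge B^0$ on $\S^2V_0$ along $Z$
 is less than $8m-8$. If $E^0$ does not vanish on $Z$, then $r\leq2$.
 Otherwise the differential of $E^0$ kills the tangent spaces of $Z$ and has
 rank at least $r$ on $p\wedge\S^2V$, so $r\leq\mathrm{codim}\,Z\leq4m$. This
 proves the claim unless $m=2$ and $r=8$. In that case $p\wedge\S^2V$ is
 transversal to $Z$, so $Z+p\wedge\S^2V$ is dense in $H$. Since $p\wedge B^0$
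 is constant along $p\wedge\S^2V$, its rank on $\S^2V_0$ would be at most $8$
 on all of $H$. But for $m=2$ every $\tau\in\mathfrak{so}(5)$ occurs as
 $\tau(x)$, and a generic one has rank $12$.

 Thus all minors of size $8m-8$ vanish on $\{\,x\,|\,v(x)\in Z\,\}$, a
 non--empty set of codimension at most $4m$. The common zero set of their top
 parts is $\{\tau(x)=0\}$, and (\ref{lead}) contradicts Lemma \ref{pencil}.
 \qed

 \begin{Corollary}[Generic Level Sets are Regular]
 \hfill\label{generic}\break
  There is an $\ell\geq2$ with the following property. Let $t$ have no
  critical points on an open set $O\subset M$, and let $g_s$ be a smooth
  finite dimensional family of metrics. Suppose that for every $x\in O$ the
  $\ell$--jet at $x$ of the Cauchy data of the level set through $x$ depends
  submersively on $s$. Then $g_s$ is regular on all of $O$ for almost every
  $s$.
 \end{Corollary}

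 \proof
 It suffices to find a semialgebraic set of codimension greater than $n$ among
 the $\ell$--jets of pairs $(h,\ff)$ at $0\in\R^d$, outside of which all pairs
 are regular. The jets with $Y=0$ have such codimension by Lemma \ref{codim},
 and so have the jets with $\ff\in\R h$, since $\binom n2-1>n$. Among the
 remaining jets let $Z_\ell$ be the Zariski closed set of those which do not
 witness regularity.

 We show below that every jet in $Z_\ell$ has a regular extension. The rest
 is a familiar argument from singularity theory \cite{to}. The sets of jets in
 $Z_\ell$, all of whose extensions lie in $Z_{\ell'}$, are Zariski closed,
 decrease with $\ell'$ and have empty intersection. So one of them is empty,
 whence $\mathrm{cod}\,Z_{\ell'}>\mathrm{cod}\,Z_\ell$, and the
 codimensions tend to infinity.

 Represent the jet by polynomials $(h,K_0)$ and keep $h$ fixed. For a general
 second fundamental form $K$ the values of $Y$ on constant tensors are
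 analytic functions of $x$, $K$ and $y:=\partial K$. One of them, say $X$,
 does not vanish at the given jet, and we may assume that its first component
 $X^1$ does not. By Lemma \ref{full} there are further values
 $X_1,\ldots,X_d$ such that
 $$
  D(x,K,y)\;\;:=\;\;E(K)\;\det(X_1,\ldots,X_d)
 $$
 is a non--zero polynomial in $y$ for $x=0$ and $K=K_0(0)$.

 Let $c_0(s)$ be the integral curve of $X/X^1$ through $0$ for $K_0$ and let
 $y_0:=\partial K_0\circ c_0$. There are arbitrarily small $z$ and $s_0>0$
 with $D(c_0,K_0\circ c_0,y_0+z)\neq0$ at $s_0$. Put
 $y(s):=y_0(s)+(s/s_0)^jz$ and solve
 $$
  \dot c\;=\;(X/X^1)(c,\kappa,y)\qquad\dot\kappa\;=\;y\,\dot c\qquad
  c(0)=0\qquad\kappa(0)=K_0(0)
 $$
 For $j\to\infty$ the solution converges uniformly on $[0,s_0]$ to
 $(c_0,K_0\circ c_0)$. For large $j$ the analytic function $D(c,\kappa,y)$ is
 thus non--zero at $s_0$ and has finite order at $0$. The tensor
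 $$
  K(x)\;:=\;K_0(x)+(\kappa-K_0\circ c)(x_1)+
  \sum_{i\geq2}(y_i-\partial_iK_0\circ c)(x_1)\,(x_i-c_i(x_1))
 $$
 has $1$--jet $(\kappa,y)$ along $c$ and differs from $K_0$ by $O(x_1^j)$. For
 $K$ both $E(K)$ and $\Delta:=\det(X_1,\ldots,X_d)$ therefore have finite
 order along $X$. By Cramer's rule $\Delta X'$ is a combination of flux fields
 for every vector field $X'$. Iterating the identity
 $(X\Delta)X'=[X,\Delta X']-\Delta[X,X']$ we conclude that the brackets span
 at $0$.
 \qed

 \pfill
 Jets of metrics map submersively to jets of Cauchy data. So metrics with
 regular boundary are dense. Moreover a metric which is regular outside a
 compact set of interior non--critical points can be made regular there as
 well, by a $C^\infty$--small perturbation supported in any given neighborhood
 of this set.

\section{Solution of the Tangential Transgression Problem}\label{wave}
 In this section $M_0$ is a compact, connected, oriented $n$--manifold with
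 boundary, $t$ is a function on $M_0$ without critical points and $g_0$ is a
 metric which is regular everywhere. We will solve $P(g)=\omega$ for
 \begin{equation}\label{task}
  \omega\;\;=\;\;P(g_0)\;+\;d(\,dt\wedge\gamma_0\,)
 \end{equation}
 where $\gamma_0$ is an arbitrary $(n-2)$--form compactly supported in the
 interior.

 \pfill
 Into sections depending on an additional angle $\theta\in\R/2\pi\Z$ we
 substitute $\theta=\lambda t$, with a large parameter $\lambda$. Differential
 expressions can be evaluated before this substitution by replacing $\nabla$
 with $\nabla+\lambda\,dt\otimes\partial_\theta$. In this sense $P(g+U)$ and
 $T(g,g+U)$ are forms depending on $\theta$. Denoting the mean over $\theta$
 by a bar we get from (\ref{trans}):
 \begin{equation}\label{mean}
  \overline{P(g+U)}\;\;=\;\;P(g)\;+\;d\;\overline{T(g,g+U)}
 \end{equation}
 With $\kappa:=\lambda^{-\frac14}$ we consider perturbations
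 \begin{equation}\label{ansatz}
  U\;\;=\;\;\rho\,\kappa^6\,W\;+\;\rho\,\kappa^7\,W'\;+\;
  \rho^2\kappa^3\,\varphi\,dt^2
 \end{equation}
 where $W$ and $W'$ are symmetric tensors of mean zero, and the functions
 $\varphi$ and $0<\rho\leq1$ do not depend on $\theta$. By a remainder we mean
 a polynomial in $\kappa$, $\rho$, $g^{-1}$, $(g+U)^{-1}$ and the derivatives
 of $g$, $t$, $d\log\rho$, $W$, $W'$, $\varphi$, with degree and order bounded
 in terms of $n$, or the mean of such a polynomial.

 \begin{Lemma}[Transgression Form of a Wave]
 \hfill\label{expand}\break
  For every metric $g$ the form $T(g,g+U)$ is a remainder, and there are
  remainders $G_i$ with:
  \begin{eqnarray*}
   P(g+U)&=&P(g)\;-\;{\textstyle\frac12}\,\rho\,\kappa^{-2}\,|dt|\,
   dt\wedge E(W_{\theta\theta}+\kappa W'_{\theta\theta})\;+\;\rho\,G_1\\[3pt]
   \overline{T(g,g+U)}&=&-\,{\textstyle\frac18}\,\rho^2|dt|^2\,
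   dt\wedge\overline{B(W_\theta,W_{\theta\theta})}
   +\kappa^3\,T'(\rho^2\varphi\,dt^2)
   +\rho^2\kappa\,(\,dt\wedge G_2+\kappa^3G_3\,)
  \end{eqnarray*}
 \end{Lemma}

 \proof
 Write $\ast$ for any remainder. We have $U=\rho\kappa^3\ast$, and by
 (\ref{chr}) and (\ref{symb}):
 $$
  \Gamma\;=\;\Gamma'(U)+\rho^2\kappa^5\ast
  \qquad
  \Gamma'(U)\;=\;{\textstyle\frac\lambda2}\,
  (dt\otimes U_\theta-U_\theta\wedge\grad t)
  +\Gamma'(\overline U)+\rho\kappa^6\ast
 $$
 Here $\lambda U_\theta=\rho\kappa^2(W_\theta+\kappa W'_\theta)$, and
 $\Gamma'(\overline U)=\rho^2\kappa^3\ast$ does not depend on $\theta$. Hence
 $\Gamma=\rho\kappa^2\ast$ and
 $R_s=R+s\lambda\,dt\wedge\Gamma_\theta+\rho\kappa^2\ast$ with:
 $$
  \lambda\,dt\wedge\Gamma_\theta\;\;=\;\;
  dt\wedge\Big(-{\textstyle\frac12}\,\rho\,\kappa^{-2}\,
  (W_{\theta\theta}+\kappa W'_{\theta\theta})\wedge\grad t
  \;+\;\rho\kappa\,\ast\Big)
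 $$
 This is the only large term, and it occurs at most once in any product.
 Expanding $P(R_1)$ gives the first formula. Expanding (\ref{trans}) gives
 $$
  T\;=\;T'(U)\;+\;{\textstyle\binom k2}\,
  P(\Gamma,\lambda\,dt\wedge\Gamma_\theta,R,\ldots,R)
  \;+\;\rho^2\kappa^2\,dt\wedge\ast\;+\;\rho^2\kappa^4\ast
 $$
 The mean of the first summand is $T'(\overline U)$, and the second summand
 equals $-\frac18\rho^2|dt|^2dt\wedge B(W_\theta,W_{\theta\theta})
 +\rho^2\kappa\,dt\wedge\ast$.
 \qed

 \pfill
 The $j$--th harmonic $W=A\cos j\theta+A'\sin j\theta$ satisfies
 $B(W_\theta,W_{\theta\theta})=j^3B(A,A')$, and different harmonics do not
 interact in the mean. We now show that the resulting linear system is
 solvable.

 Fix on $M_0$ a volume form $\vol$, a background metric and connection, and
 finitely many vector fields $Z_i$ spanning the tangent spaces of the level
 sets. Tensors on the level sets are extended to $M_0$ using the background
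 metric. Let $\|u\|_j$ be the $C^j$--norm. Let $\|u\|_*$ be the maximum norm
 of $u$, $\nabla u$ and their derivatives along the $Z_i$ up to a fixed large
 order. By compactness this order and $0<\epsilon_0<\frac12$ can be chosen
 such that the conditions of Definition \ref{reg} hold uniformly for all $g$
 with $\|g-g_0\|_*\leq\epsilon_0$.

 \begin{Lemma}[Solution of the Linear System]
 \hfill\label{linear}\break
  For every such $g$ there are finitely many sections $A_j,A'_j$ of $\ker E$,
  a tensor $C$ with $-\frac12|dt|\,dt\wedge E(C)=\vol$ and linear differential
  operators $\mathcal A_j$, $\mathcal F$, $\mathcal G$ such that
  $$
   d(dt\wedge\gamma)\;=\;d\Big(dt\wedge\sum_j(\mathcal A_j\gamma)\,B_j\Big)
   \qquad\quad
   d\beta\;=\;d\Big(T'((\mathcal F\beta)\,dt^2)+dt\wedge\mathcal G\beta\Big)
  $$
  for all forms $\gamma$ and $\beta$ of degree $n-2$ and $n-1$, where
  $B_j:=-\frac18j^3|dt|^2B(A_j,A'_j)$. If $\|g\|_i=O(\mu^i)$ for all $i$, then
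  these tensors and the coefficients of these operators have $C^i$--norms
  $O(\mu^{c_0(i+1)})$. The orders and the constant $c_0\geq2$ do not depend on
  $g$.
 \end{Lemma}

 \proof
 Let $C$ be the appropriate multiple of the tensor dual to $E$. Project a
 fixed spanning set of $\S^2T^*\Sigma$ along $C$ to $\ker E$ and let
 $(A_j,A'_j)$ run through all pairs of the resulting sections.

 The equation $X\ins\vol=dt\wedge\gamma$ identifies the forms divisible by
 $dt$ with the vector fields $X$ tangent to the level sets. Let $X_j$
 correspond to $dt\wedge B_j$. Call $X$ reachable if there are differential
 operators $\mathcal D_j$ with $\dv(aX)=\dv\sum(\mathcal D_ja)X_j$ for all
 functions $a$. The reachable fields form a module containing the $X_j$. It is
 closed under brackets because:
 $$
  \dv(\,a\,[X,X']\,)\;\;=\;\;\dv(\;\dv(aX')\,X\;-\;\dv(aX)\,X'\;)
 $$
 Every tangent field is a combination of the brackets of bounded length, with
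 coefficients given by the method of least squares. This defines the
 $\mathcal A_j$.

 Write (\ref{lapse}) as $T'(\varphi\,dt^2)|_\Sigma=f\varphi\,\vol_\Sigma$ with
 $dt\wedge\vol_\Sigma=\vol$. By regularity $1=\sum c_IZ_If$, where $Z_I$ runs
 through the products of the $Z_i$ of bounded length and
 $c_I:=Z_If/\sum_J(Z_Jf)^2$. Multiply this identity by $\beta|_\Sigma$ and
 integrate by parts along the level sets. The result is
 $\beta|_\Sigma=f\,(\mathcal F\beta)\,\vol_\Sigma+(d\mathcal S\beta)|_\Sigma$
 with differential operators $\mathcal F$ and $\mathcal S$. So
 $\beta-T'((\mathcal F\beta)dt^2)-d\mathcal S\beta$ is divisible by $dt$,
 which defines $\mathcal G$.

 All coefficients are fixed polynomials in the derivatives of $g$, in $g^{-1}$
 and $|dt|^{\pm1}$, and in the reciprocals of $|E|^2$, of $\sum(Z_Jf)^2$ and
 of the Gram determinant of the brackets. These three functions are uniformly
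 bounded below, and the estimate follows.
 \qed

 \pfill
 Choose a collar $\partial M_0\times[0,4[$ disjoint from the support of
 $\gamma_0$ and let $M_r$ be the complement of $\partial M_0\times[0,r[$. In
 the next lemma the implicit constants may depend on $j$, $b$, $L$ and on the
 constants in the hypotheses, but not on $\mu$, $\delta$ or $r$.

 \begin{Lemma}[Approximate Solutions of Arbitrary Accuracy]
 \hfill\label{approx}\break
  There are constants $c$ and $b_0\geq2c+n$ such that the following holds for
  $b\geq b_0$, for all $L$ and for all sufficiently large $\mu$. Put
  $\lambda:=\mu^b$, let $0<\delta\leq1$ and $\frac12\leq r\leq1$. Suppose that
  $\|g-g_0\|_*\leq\epsilon_0$ and
  $$
   \omega-P(g)\;=\;\delta^2\,d(\,dt\wedge\gamma+\kappa^3\beta\,)
   \qquad\quad
   \|g\|_j+\|\gamma\|_j+\|\beta\|_j\;\lesssim\;\mu^j\quad\textrm{for all }j
  $$
  with $\gamma$ and $\beta$ supported in $M_r$. Then there is a $u$ supported
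  in $M_{r-2/\mu}$ such that for all $j\geq1$:
  $$
   \|\omega-P(g+u)\|_0\lesssim\lambda^{-L}\qquad
   \|u\|_j\lesssim\delta\,\mu^c\,\lambda^{j-\frac32}\qquad
   \|u\|_*\lesssim\delta\,\mu^c\,\lambda^{-\frac12}
  $$
 \end{Lemma}

 \proof
 For $i=1,2,3$ let $0\leq\chi_i\leq1$ be a cutoff function equal to $1$ on
 $M_{r-(i-1)/\mu}$ and supported in $M_{r-i/\mu}$, with
 $\|\chi_i\|_j\lesssim\mu^j$. Put $\nu:=\mu^{c_0}$. We say that a section has
 size $a$ if its derivatives of each order $j$ in $(x,\theta)$ are
 $\lesssim a\nu^j$. The weight $\rho:=\delta\,\lambda^{(L+3)(\chi_1-1)}$
 equals $\delta$ on $M_r$, and $d\log\rho$ has size $\nu$. In (\ref{ansatz})
 we take
 $$
  W\;=\;\sum_j(\,A_j\cos j\theta+a_jA'_j\sin j\theta\,)\qquad\qquad W'\;=\;w\,C
 $$
 with unknown functions $z=(a_j,\varphi,w)$, where only $w$ depends on
 $\theta$ and $\overline w=0$. Note that $E(W)=0$. With the abbreviations
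 $\tilde\gamma:=\rho^2(\gamma-\kappa G_2)$ and
 $\tilde\beta:=\rho^2(\beta-\kappa G_3)$ consider the system:
 \begin{equation}\label{sys}
  \rho^2a_j=\mathcal A_j(\tilde\gamma+\kappa^3\mathcal G\tilde\beta)
  \qquad
  \rho^2\varphi=\mathcal F\tilde\beta
  \qquad
  w_{\theta\theta}\,\vol=-\,\kappa\,(G_1-\overline{G_1})
 \end{equation}
 By Lemma \ref{expand} the last equation says that $P(g+U)$ does not depend on
 $\theta$. By (\ref{mean}) and Lemma \ref{linear} the first two say that its
 mean is $\omega$.

 The system has the form $z=z_0+\kappa\,G(z)$, where $z_0$ has size
 $\nu^{c_1}$ for a fixed $c_1$. The operator $G$ is built from remainders,
 from differential operators of fixed order conjugated by $\rho^2$ and from
 integrations in $\theta$. Hence there is a fixed $c_2$ such that, for $z$ and
 $z'$ of size $\nu^{c_1}$ with difference of size $a$, the sections $G(z)$ and
 $G(z)-G(z')$ have size $\nu^{c_2}$ and $a\nu^{c_2}$, and likewise for the
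 $G_i$. Here we choose $b_0$ so large that $U$ has size $\kappa$ for such $z$,
 which controls $(g+U)^{-1}$, and that $\kappa\nu^{c_2}\leq\kappa^{\frac12}$.

 The iterates $z_{i+1}:=z_0+\kappa G(z_i)$ then have size $\nu^{c_1}$, and
 $z_{i+1}-z_i$ has size $\kappa^{i/2}$. The iterate $z_{i+1}$ solves
 (\ref{sys}) with the remainders evaluated at $z_i$. For the corresponding $U$
 the form $P(g+U)-\omega$ is thus linear in the differences of the remainders
 at $z_{i+1}$ and $z_i$ and their first derivatives. It has size
 $\lambda^{-L}$ once $i$ is large in terms of $L$.

 Put $u:=\chi_2\,U(\cdot,\lambda t)$. Where $\chi_2\neq1$ we have
 $\omega=P(g)$ and $\rho\leq\lambda^{-L-3}$, so the error is
 $\lesssim\lambda^{-L}$ there too. The estimates for $u$ follow from
 (\ref{ansatz}), because derivatives along the level sets do not act on
 $\lambda t$.
 \qed

 \pfill
 The exponent $b$ does not depend on the accuracy $L$. This is the reason why
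 the following iteration converges in $C^\infty$ and not merely in a H\"older
 space.

 \begin{Theorem}[Tangential Transgression Problem]
 \hfill\label{tang}\break
  For $\omega$ as in (\ref{task}) and $\alpha<\frac12$ there are smooth
  solutions of $P(g_0+u)=\omega$, compactly supported in the interior of
  $M_0$, with arbitrarily small $C^{1,\alpha}$--norm.
 \end{Theorem}

 \proof
 We may assume $\alpha>0$ and fix $b\geq b_0$ with $b(\frac12-\alpha)>c$. Let
 $S_\mu$ be the usual smoothing operators \cite{n2} on a closed manifold
 containing $M_0$, which satisfy $\|S_\mu u\|_j\lesssim\mu^j\|u\|_0$ and
 $\|u-S_\mu u\|_j\lesssim\mu^{j-i}\|u\|_i$ for $i\geq j$.

 One step of the iteration applies Lemma \ref{approx} to a metric $g_0+u$,
 with $u$ supported in $M_r$, to obtain a correction $u_1$, and replaces $u$
 and $\mu$ by:
 $$
  u'\;:=\;\chi_3\,S_{\mu'}(u+u_1)\qquad\qquad\mu'\;:=\;\lambda^2
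 $$
 Since $\|u+u_1\|_i\lesssim\lambda^i$ for all $i$, the difference $u'-u-u_1$
 is smaller than any power of $\lambda^{-1}$ in any $C^j$--norm. Hence we still
 have $\|\omega-P(g_0+u')\|_0\lesssim\lambda^{-L}$. Since $\|u+u_1\|_0\leq1$,
 we gain the bounds $\|u'\|_j\leq C_j\mu'^j$ with constants $C_j$ that are the
 same in all steps. Let us say that $u$ has frequency $\mu$ and accuracy $q$
 if $\|u\|_j\leq C_j\mu^j$ for all $j$ and if $e:=\omega-P(g_0+u)$ satisfies
 $\|e\|_0\leq\mu^{-q}$.

 The first step uses $u=0$, $\delta=r=1$, $\gamma=\gamma_0$ and $\beta=0$. By
 interpolation the $C^{1,\alpha}$--norm and the norm $\|\cdot\|_*$ of the
 result are $\lesssim\mu^c\lambda^{\alpha-\frac12}$. So we obtain
 perturbations of any given accuracy and of arbitrarily large frequency, which
 are arbitrarily small in both norms.

 For the later steps we need a linear operator $\mathcal P$, bounded in every
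 $C^j$, which assigns to an $n$--form $e$ of integral zero supported in $M_r$,
 $r\leq1$, a primitive supported in $M_r$. To construct it push $e$ into $M_2$
 with an inward flow along the collar. The difference has a primitive
 supported in $M_r$ by Cartan's homotopy formula. To the pushed form apply the
 compactly supported Poincar\'e Lemma in the connected interior of $M_1$.

 Now let $u$ have frequency $\mu$ and accuracy $q$, with support in $M_r$ and
 $\|u\|_*\leq\epsilon_0$. Then $e$ has integral zero and
 $\|e\|_j\lesssim\mu^{j+n}$. Interpolation between $\|e\|_0$ and $\|e\|_{2j}$
 gives $\|e\|_j\lesssim\mu^{j+(n-q)/2}$. For $q\geq q_0$, with $q_0$ large in
 terms of $n$, $b$ and $c$, we can thus perform a step with:
 $$
  \delta\;=\;\mu^{-q/5}\qquad\gamma\;=\;0\qquad
  \beta\;=\;\delta^{-2}\kappa^{-3}\,\mathcal Pe\qquad L\;=\;2q+3
 $$
 There is a threshold $\mu(q)$ such that for $\mu\geq\mu(q)$ the result $u'$
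 has frequency $\mu^{2b}$ and accuracy $q+1$, is supported in $M_{r-3/\mu}$
 and satisfies:
 $$
  \|u'-u\|_j\;\;\leq\;\;\mu^{-1}\qquad\textrm{for all }\;j\leq\frac q{10b}
 $$
 We enlarge $q_0$ so that these norms dominate $\|\cdot\|_*$ and
 $\|\cdot\|_2$. Start with accuracy $q_0$ and a very large frequency and
 repeat the step, raising $q$ by one whenever the frequency has reached
 $\mu(q+1)$. Then $q\to\infty$, and the sum of all the $\mu^{-1}$ is as small
 as we like. So $r\geq\frac12$ and $\|u\|_*\leq\epsilon_0$ persist, and the
 sequence converges in every $C^j$ to the desired solution.
 \qed

\section{Prescribed Densities of Multiplicative Sequences}\label{fin}
 In this final section we reduce Theorem \ref{main} to Theorem \ref{tang}. The
 condition on the integral is necessary by (\ref{trans}), so we assume it from
 now on.

 \pfill
 Choose a Morse function $t$ on $M$ with $\partial M$ as its top level, and
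 with distinct critical values ordered by index. We can arrange that there is
 one critical point of index $0$, and one or none of index $n$ according to
 whether $\partial M$ is empty or not \cite{mi}. Let $M^*$ be the set of
 non--critical interior points.

 The level sets of $t$ in $M^*$ are connected. Indeed the attaching spheres
 for the indices $1,\ldots,n-2$ have codimension at least $2$ in their level,
 so connectedness propagates upwards through these critical values. It
 propagates downwards from the top through those of index $n-1$.

 The points near which $\omega$ vanishes either identically or nowhere are
 dense. After composing $t$ with a diffeomorphism supported in the interior we
 may therefore assume that $\omega$ has constant coefficient in some chart
 around each critical point.

 \begin{Lemma}[Regular Solutions near the Critical Points]
 \hfill\label{local}\break
  Arbitrarily $C^{1,\alpha}$--close to $g_0$ there is a metric $g$, equal to
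  $g_0$ near $\partial M$, which is regular on $M^*$ and solves $P(g)=\omega$
  near all critical points of $t$.
 \end{Lemma}

 \proof
 Work in such a chart centered at a critical point. By Lemma \ref{codim} the
 algebraic curvature tensors with $E=0$ on some hyperplane have codimension at
 least $(n+1)-(n-1)=2$. By (\ref{aff}) those with $P(R)=\omega(0)$ contain a
 hypersurface. So the $1$--jet of $g_0$ at $0$ extends to a $2$--jet which
 solves the equation at $0$ and has $E\neq0$ on every hyperplane. Choose a
 constant tensor $C$ with $E(C)\neq0$ on the hyperplane $x_1=0$.

 For polynomial metrics $s$ of degree at most $\ell+1$ with $2$--jet near the
 chosen one, equation (\ref{aff}) allows us to solve $P(s+fC)=\omega$ for
 $\partial_1^2f$. The Theorem of Cauchy--Kovalevskaya with zero data on
 $x_1=0$ provides local solutions $g_s=s+f_sC$, analytic in $(x,s)$. Again by
 (\ref{aff}) the $(\ell+1)$--jets at $x$ which solve the equation to order
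 $\ell-1$ form, near our $2$--jet, a manifold $\mathcal J_x$ depending
 smoothly on $x$. The map $s\mapsto j^{\ell+1}_0g_s$ is a retraction onto
 $\mathcal J_0$. Fix $s_0\in\mathcal J_0$ over the chosen $2$--jet. Then
 $s\mapsto j^{\ell+1}_xg_s$ is a submersion to $\mathcal J_x$ for $(x,s)$ near
 $(0,s_0)$.

 For small $x\neq0$ we have $E\neq0$ on the level set of $t$ through $x$.
 Variations divisible by $(t-t(x))^2$ preserve the Cauchy data of this level
 set, while by (\ref{aff}) they produce all variations of the $(\ell-1)$--jet
 of $P$. So $\mathcal J_x$ maps submersively to the $\ell$--jets of Cauchy
 data. By Corollary \ref{generic} almost every $g_s$ near $g_{s_0}$ is regular
 on a fixed punctured ball.

 Since $g_{s_0}-g_0=O(|x|^2)$, gluing $g_{s_0}$ into $g_0$ with a cutoff of
 small radius is a $C^{1,\alpha}$--small change. This remains true for a
 generic $s$ close to $s_0$. The resulting metric is regular near $\partial M$
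 and in punctured neighborhoods of the critical points. A small perturbation
 with compact support in $M^*$ makes it regular on all of $M^*$.
 \qed

 \pfill
 It remains to distribute the total mass correctly among the level sets
 $\Sigma_s$. For a metric $g$ as in Lemma \ref{local} the function
 $F_g(s):=\int_{t\leq s}(\omega-P(g))$ is smooth and vanishes near the extreme
 values of $t$. For $u$ compactly supported in $M^*$ Stokes' Theorem gives:
 $$
  F_{g+u}(s)\;\;=\;\;F_g(s)\;-\;\int_{\Sigma_s}T(g,g+u)
 $$

 \begin{Lemma}[Balancing the Level Sets]
 \hfill\label{balance}\break
  The metric of Lemma \ref{local} can be chosen such that $F_g$ vanishes
  identically.
 \end{Lemma}

 \proof
 At every point of $M^*$ some flux field is non--zero. So there are local
 tensors $A,A'$ and a local function $x$ with $dx\wedge B(A,A')\neq0$ on the
 level set. For $\psi:=t+\epsilon x$ the form
 $$
  \Phi\;\;:=\;\;-\,{\textstyle\frac18}\,k(k-1)\;d\psi\wedge
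  P(A\wedge\grad\psi,\,A'\wedge\grad\psi,\,R,\ldots,R)
 $$
 restricts on the level set to
 $-\frac\epsilon8|dt|^2dx\wedge B(A,A')+O(\epsilon^2)$, which is non--zero for
 small $\epsilon$. Cover the support of $F_g$ by the open $t$--ranges of
 finitely many arcs transversal to the levels, each inside a neighborhood with
 such data. By general position the arcs have thin tubular neighborhoods with
 disjoint compact closures in $M^*$. A partition of unity in $s$ provides
 functions $a_i$ compactly supported in these tubes with
 $\sum_i\int_{\Sigma_s}a_i\Phi_i=F_g(s)$. Let $\chi_i$ be a cutoff function in
 the $i$--th tube, equal to $1$ on the support of $a_i$, and put:
 $$
  u\;\;:=\;\;\lambda^{-\frac32}\sum_i
  (\,\chi_iA_i\cos\lambda\psi_i\;+\;a_iA'_i\sin\lambda\psi_i\,)
 $$
 Apply Lemma \ref{expand} in each tube with $\psi_i$ in place of $t$ and with
 $\rho=1$, $W'=0$, $\varphi=0$. The transgression form is bounded in
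 $C^\infty$ as a function of $(x,\theta)$, and its mean converges to
 $a_i\Phi_i$ in $C^\infty$. The integral of its oscillating part over
 $\Sigma_s$ decays rapidly together with all its derivatives in $s$, by
 integration by parts, since $d\psi_i\neq0$ on $\Sigma_s$. For
 $\lambda\to\infty$ we thus have $u\to0$ in $C^{1,\alpha}$ and $F_{g+u}\to0$
 in $C^\infty$. An arbitrarily small further perturbation inside the tubes
 restores regularity. Call the result $g'$.

 Let $\chi\geq0$ be compactly supported in $M^*$ away from the tubes, and not
 identically zero on any level meeting their closures. Put
 $\varphi:=\chi\,E(\ff)$, with $E(\ff)$ regarded as a function. Adding
 $a(t)\,\varphi\,dt^2$ to the metric changes $N$ and $\ff$ along $\Sigma_s$ in
 a way that involves $a(s)$ but no derivative of $a$. Hence it lowers
 $F_{g'}(s)$ by $\Psi(s,a(s))$ for a smooth function $\Psi$ with
 $\Psi(s,0)=0$. This function does not depend on $\lambda$, because $g'=g$
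 near the support of $\chi$. By (\ref{lapse}) and regularity
 $$
  \frac{\partial\Psi}{\partial a}(s,0)\;\;=\;\;
  -\,\frac12\int_{\Sigma_s}|dt|^2\,\chi\,E(\ff)^2\;\;\neq\;\;0
 $$
 on all levels meeting the closed tubes. For large $\lambda$ the Implicit
 Function Theorem solves $\Psi(s,a(s))=F_{g'}(s)$ with a $C^\infty$--small
 function $a$ supported in the support of $F_{g'}$. This last change preserves
 regularity.
 \qed

 \pfill
 In order to complete the proof of Theorem \ref{main} take the metric $g$ of
 Lemma \ref{balance}. The form $\omega-P(g)=dt\wedge e$ has compact support in
 $M^*$, and $\int_{\Sigma_s}e=F'_g(s)=0$ for all $s$. Since the level sets in
 $M^*$ are connected, the compactly supported Poincar\'e Lemma provides
 primitives of $e$ along them, depending smoothly on $s$ near any given value.
 Patching these with a partition of unity in $t$ we get
 $$
  \omega\;-\;P(g)\;\;=\;\;d(\,dt\wedge\gamma_0\,)
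 $$
 with $\gamma_0$ compactly supported in $M^*$. Let $M_0$ be the complement in
 $M$ of sufficiently small balls around the critical points and of a
 sufficiently thin collar of $\partial M$. Theorem \ref{tang} provides a
 smooth, arbitrarily $C^{1,\alpha}$--small tensor $u$, compactly supported in
 the interior of $M_0$, with $P(g+u)=\omega$ on $M_0$. Outside $M_0$ the
 equation holds already, so $g+u$ is the required metric.
 \qed

\begin{thebibliography}{99999}
 \bibitem[APS]{aps}
  \textsc{Atiyah, M., Patodi, V.~\& Singer, I.:}\quad
  \textit{Spectral asymmetry and Riemannian geometry I,\ }
  Math.~Proc.~Cambridge Philos.~Soc.~77 (1975), 43--69.
 \bibitem[Bo]{bo}
  \textsc{Borel, A.:}\quad
  \textit{Linear Algebraic Groups,\ }
  Graduate Texts in Mathematics 126, Springer (1991).
 \bibitem[CS]{cs}
  \textsc{Chern, S.-S.~\& Simons, J.:}\quad
  \textit{Characteristic forms and geometric invariants,\ }
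  Ann.~of Math.~99 (1974), 48--69.
 \bibitem[D]{d}
  \textsc{Datta, M.:}\quad
  \textit{Connections with prescribed first Pontrjagin form,\ }
  Trans.~Amer.~Math.~Soc.~355 (2003), 3813--3824.
 \bibitem[FM]{fm}
  \textsc{Ferreiro P\'erez, R.~\& Mu\~noz Masqu\'e, J.:}\quad
  \textit{Pontryagin forms on $(4k-2)$--manifolds and symplectic structures on
  the spaces of Riemannian metrics,\ } arXiv:math/0507076.
 \bibitem[Gl]{gl}
  \textsc{Gluck, H.:}\quad
  \textit{Manifolds with preassigned curvature -- a survey,\ }
  Bull.~Amer.~Math.~Soc.~81 (1975), 313--329.
 \bibitem[Gr]{gr}
  \textsc{Gromov, M.:}\quad
  \textit{Partial Differential Relations,\ } Springer (1986).
 \bibitem[K\"a]{ka}
  \textsc{K\"all\'en, A.:}\quad
  \textit{Isometric embedding of a smooth compact manifold with a metric of
  low regularity,\ } Ark.~Mat.~16 (1978), 29--50.
 \bibitem[KW]{kw}
  \textsc{Kazdan, J.~\& Warner, F.:}\quad
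  \textit{Curvature functions for compact $2$--manifolds,\ }
  Ann.~of Math.~99 (1974), 14--47.
 \bibitem[M]{mi}
  \textsc{Milnor, J.:}\quad
  \textit{Lectures on the h--Cobordism Theorem,\ }
  Princeton University Press (1965).
 \bibitem[N1]{n1}
  \textsc{Nash, J.:}\quad
  \textit{$C^1$ isometric imbeddings,\ } Ann.~of Math.~60 (1954), 383--396.
 \bibitem[N2]{n2}
  \textsc{Nash, J.:}\quad
  \textit{The imbedding problem for Riemannian manifolds,\ }
  Ann.~of Math.~63 (1956), 20--63.
 \bibitem[P]{pi}
  \textsc{Pingali, V.:}\quad
  \textit{Representability of Chern--Weil forms,\ }
  Math.~Z.~288 (2018), 629--641.
 \bibitem[Th]{th}
  \textsc{Thompson, R.:}\quad
  \textit{Pencils of complex and real symmetric and skew matrices,\ }
  Linear Algebra Appl.~147 (1991), 323--371.
 \bibitem[To]{to}
  \textsc{Tougeron, J.-C.:}\quad
  \textit{Id\'eaux de fonctions diff\'erentiables,\ } Springer (1972).
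 \bibitem[WW]{ww}
  \textsc{Wallach, N.~\& Warner, F.:}\quad
  \textit{Curvature forms for $2$--manifolds,\ }
  Proc.~Amer.~Math.~Soc.~25 (1970), 712--713.
 \bibitem[We]{w}
  \textsc{Weingart, G.:}\quad
  \textit{About the Eta--Invariants of Berger Spheres,\ } arXiv:1707.06376.
 \bibitem[Y]{y}
  \textsc{Yau, S.-T.:}\quad
  \textit{On the Ricci curvature of a compact K\"ahler manifold and the
  complex Monge--Amp\`ere equation I,\ }
  Comm.~Pure Appl.~Math.~31 (1978), 339--411.
\end{thebibliography}
\end{document}
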